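\documentclass[11pt]{article}
\usepackage[margin=24mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbb E}\def\P{\mathbb P}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cK{\mathcal K}
\def\cN{\mathcal N}\def\cP{\mathcal P}\def\cS{\mathcal S}\def\cU{\mathcal U}
\def\cV{\mathcal V}\def\dG{d\Gamma}\def\one{\mathbf 1}
\def\la{\langle}\def\ra{\rangle}\def\ls{\lesssim}
\def\g{\gamma}\def\k{\kappa}\def\om{\omega}
\def\pf{\noindent{\bf Proof.} }
\begin{document}
\title{Fluctuations for stationary coupled KPZ equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
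\maketitle

We study a system of KPZ equations with distinct characteristic velocities and a symmetric quadratic coupling of arbitrary fixed strength. The dissipation is a viscosity plus an arbitrarily weak fractional term of index slightly above $3/2$, which disappears under the KPZ scaling. For this system we prove the decoupling hypothesis of nonlinear fluctuating hydrodynamics: in the stationary state the normal modes converge to independent stationary KPZ fixed points. In particular the heights along the characteristics have independent Baik--Rains limits. No exact formula and no monotonicity is used for the coupled system. The proof rests on a smoothing estimate for the KPZ equation, a normal form for long waves, and an orthogonality between the forward and the backward evolution at short distances.

\section{Introduction}

For a one dimensional system with one conservation law, the KPZ scaling theory predicts that the stationary current integrated along a characteristic has fluctuations of order $t^{1/3}$, with the Baik--Rains law $F_0$ \cite{BR}. The amplitude should depend only on the susceptibility and the curvature of the flux. Imamura and Sasamoto \cite{IS} confirmed this for $q$-TASEP through a Fredholm determinant formula. Earlier confirmations include TASEP \cite{FS} and the KPZ equation \cite{BCFV}. The full space-time limit is the KPZ fixed point \cite{MQR,DOV} started from a Brownian motion.

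Most physical systems conserve several quantities. According to nonlinear fluctuating hydrodynamics \cite{vB,Sp}, their normal modes obey coupled KPZ equations. The central assumption of that theory is the \emph{decoupling hypothesis}: if the modes travel at distinct velocities and each one is coupled to itself, then all cross couplings can be ignored for large times. Each mode should then follow the scaling theory for one conservation law. This was formulated and tested numerically by Ferrari, Sasamoto and Spohn \cite{FSS}; see also \cite{MS,PSSS}.

The rigorous support that we know of is of three kinds. First, Chen, de Gier, Hiki, Sasamoto and Usui \cite{CGHSU} found a product of Tracy--Widom and Gaussian laws for a crossing probability in an integrable two-species process. Second, weakly asymmetric systems have been studied on the time scale where the limit is a system of stochastic Burgers equations, e.g.\ in \cite{BFS,CGMO,DS}. That scale does not reach the KPZ fixed point. Third, Doyon \cite{Do} derived bounds on the exponents from clustering assumptions. To our knowledge the limit law has not been identified for any system with generic cross couplings.

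We consider, for $x\in\R$ and $1\le i\le n$,
\begin{equation}\label{eq}
\partial_th_i=-c_i\partial_xh_i+\frac12\sum_{j,l=1}^nG_{ijl}\,\partial_xh_j\,\partial_xh_l
+\frac12\partial_x^2h_i-\frac\sigma2|\partial_x|^\g h_i+\eta_i .
\end{equation}
The $\eta_i$ are independent Gaussian noises, white in time, with spatial spectral density $1+\sigma|k|^{\g-2}$. Throughout the paper we assume:
\begin{itemize}
\item[(A1)] $G_{ijl}$ is symmetric in its three indices, and $g_i:=G_{iii}\ne0$ for all $i$;
\item[(A2)] $c_1,\dots,c_n$ are distinct;
\item[(A3)] $\sigma>0$ and $\frac32<\g\le\frac32+\frac1{40}$.
\end{itemize}
The symmetry in (A1) is the usual trilinear condition \cite{FSS,FH}. It makes the law $\mu$ of $n$ independent white noises invariant for $u=\partial_xh$. We take the stationary solution, with $h(0,0)=0$ and with the nonlinearity renormalized so that $\E h=0$. The precise definition is in section 2.

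\begin{theorem}\label{thmBR}
For all $s_1,\dots,s_n\in\R$, with real cube roots,
\[
\lim_{t\to\infty}\P\left(\frac{h_i(t,c_it)}{(g_it/2)^{1/3}}\le s_i,\ 1\le i\le n\right)=\prod_{i=1}^nF_0(s_i).
\]
\end{theorem}

This is the one point case of our main result. By the stationary KPZ fixed point we mean the field $\mathfrak h(t,x)=\sup_y\{B(y)+\mathcal L(y,0;x,t)\}$, where $\mathcal L$ is the directed landscape and $B$ is an independent two-sided Brownian motion of variance $2$.

\begin{theorem}\label{thmFP}
As $T\to\infty$ the $n$ fields
\[
(t,x)\longmapsto (g_iT/2)^{-1/3}\,h_i\big(Tt,\ c_iTt+2|g_iT/2|^{2/3}x\big),\qquad t\ge0,\ x\in\R,
\]
converge jointly, in the sense of finite dimensional distributions, to $n$ independent stationary KPZ fixed points.
\end{theorem}

All parameters are fixed as $T\to\infty$, and the cross couplings need not be small.

The assumption (A3) deserves a comment. A fractional term of this form describes symmetric long range exchanges \cite{GJ2}. Since $\g>3/2$, it is irrelevant by power counting (cf.\ \cite{MHKZ}), and neither $\sigma$ nor $\g$ appears in the limit. We use it to obtain a priori estimates for the coupled system. Although $\sigma$ may be arbitrarily small, \emph{the purely viscous case $\sigma=0$, which is the equation written in \cite{FSS,Sp}, is not covered}. The number $1/40$ has not been optimized.

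\medskip
We compare the semigroup $P_t$ of (\ref{eq}) with the semigroup $P^0_t$ of $n$ independent KPZ equations, as operators on $L^2(\mu)$. There are three ingredients.

The first is a smoothing estimate for $P_t^0$ (Theorem \ref{smooth}). It says that an arbitrary observable spends a time at most $\k^{-3/2-o(1)}$ at wave number $\k$, whereas viscosity alone gives $\k^{-2}$. The reason is that, with positive probability, the noise near a small interval shields it from all directed polymers.

The second is a normal form. Since the velocities differ, the cross couplings between long waves either oscillate or are confined to a thin resonant set. They can be removed with a small error, uniformly in time.

The remaining difference between the generators acts on short scales, and it is not small. The third ingredient shows that it has no effect. Under $P^0_t$ the distant future depends on the fine structure of $h$ only near peaks of $h$. The distant past depends on it only near valleys. A local operator cannot turn a peak into a valley, so this orthogonality survives in all orders of the Duhamel expansion.

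\medskip
Section 2 sets up the generator and the stationary solution.

Section 3 contains the estimates for the KPZ equation.

Section 4 removes the coupling of long waves, and section 5 that of short waves.

Section 6 completes the proof of the two theorems.

Appendix A states the known results on the KPZ equation that we use.

\medskip\noindent{\bf Remark.}
The idea of comparing with a solvable process with the same invariant measure, through Duhamel's formula and energy estimates, is due to Quastel and Sarkar \cite{QS}. For non-integrable exclusion processes it gives the KPZ fixed point in a regime which perturbs off TASEP; see the account in \cite{DaZh}. Fock space estimates with number weights come from Gubinelli and Perkowski \cite{GP2}. Our use of smoothing estimates and of a normal form follows the pattern of Kato \cite{Ka} and Shatah \cite{Sh}. The splitting into a sum and a difference in Lemma \ref{mass} also appears in \cite{DZloc}.

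\section{Stationary coupled KPZ equation}

Replacing $h_i$ by $-h_i$ if necessary, we assume $g_i>0$. Constants implied by $\ls$ never depend on the time horizon $T$. We put
\[
\beta=2\g-3\in(0,\tfrac1{20}],\qquad \g'=\frac{3-\beta}{2-\beta}\in(\tfrac32,\g),\qquad b(k)=\min(|k|,1)^\beta .
\]

\subsection{The generator}

We identify $\cF=L^2(\mu)$ with Fock space, with annihilation operators $a_i(k)$. Elements of $\cF$ are also viewed as functions of the increments of $h$. Write $\dG(\om)=\sum_i\int\om(k)a_i^*(k)a_i(k)dk$, and define the commuting operators
\[
\cN=\dG(1),\quad\cE=\dG(k^2),\quad\cK=\cE^{1/2},\quad\cE_\g=\dG(|k|^\g),\quad\cD=\cE+\sigma\cE_\g,\quad\cB=\dG(b).
\]
H\"older's inequality, applied separately to $|k|\le1$ and $|k|>1$, gives the second inequality in
\begin{equation}\label{holder}
\cK^\g\le\cE_\g\le(1+\cB)^{1/4}(\cK^{\g'}+\cK^\g).
\end{equation}
For $\k\in2^{\Z}$ let $\Pi_\k=\one(\k<\cK\le2\k)$. The gradient $\nabla_{i,x}=\delta/\delta h_i(x)$ takes values in $L^2(\R;\mathbb C^n)\otimes\cF$. In Fourier variables it is $-{\rm i}k\,a_i(k)$, and $\nabla^*\nabla=\cE$.

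For a symbol $v=(v_{ijl}(p,q))$ supported in $|p|\le|q|$, set
\[
\cA_+[v]=\sum_{i,j,l}\iint v_{ijl}(p,q)\,k\,a_j^*(p)a_l^*(q)a_i(k)\,dp\,dq,\qquad \cA[v]=\cA_+[v]-\cA_+[v]^* .
\]
Here and below $k=p+q$. The generator of $u$ is (cf.\ \cite{GP2})
\[
L=-\tfrac12\cD+\cC+\cA,\qquad \cC=\sum_i\int {\rm i}c_ik\,a_i^*(k)a_i(k)\,dk,
\]
where $\cA$ has the symbol $-{\rm i}(2\pi)^{-1/2}G_{ijl}\one(|p|\le|q|)$. We split $\cA=\cA^0+\cV$, where $\cA^0$ contains the terms $i=j=l$. The decoupled generator is
\[
L_0=-\tfrac12\cE+\cC+\cA^0 .
\]

Note that $\iint\om_1(p)\om_2(q)\|a_j(p)a_l(q)\phi\|^2dp\,dq\le\la\phi,\dG(\om_1)\dG(\om_2)\phi\ra$ for weights $\om_1,\om_2\ge0$. The Cauchy--Schwarz inequality therefore gives our basic bound,
\begin{equation}\label{basic}
|\la\phi,\cA_+[v]\psi\ra|\ls\|\dG(\om_1)^{1/2}\dG(\om_2)^{1/2}\phi\|\,\|\dG(\om)^{1/2}\psi\|,\qquad
\om(k)=k^2\!\int\frac{|v(p,q)|^2}{\om_1(p)\om_2(q)}dp .
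\end{equation}

We will need several generators of the form $L'=-\frac12\cD'+\cC'+\cA'$. In each of them $\cE\le\cD'\le\cD$ is a function of $(\cE,\cE_\g)$, and $\cC'$ is a purely imaginary multiplication operator in the momenta with $|\cC'|\ls\dG(|k|)$. The operator $\cA'$ is a finite sum of terms $\chi(\cE)\cA[v]\chi(\cE)$ with $v$ bounded and $\chi$ real and bounded. Let $H$ be the domain of $\cD'^{1/2}$. A \emph{weak solution} of $\partial_t\psi=L'\psi+f$, $\psi(0)=F$, is a $\psi\in L^2([0,T];H)$ which satisfies the equation when tested against vectors of $H$ with finitely many quanta.

\begin{lemma}\label{wp}
For $F\in\cF$ and $f\in L^2([0,T];H^*)$ there is a unique weak solution. It is continuous in $\cF$, and
\begin{equation}\label{energy}
\|\psi(t)\|^2+\int_0^t\la\psi,\cD'\psi\ra=\|F\|^2+2\,{\rm Re}\int_0^t\la\psi,f\ra .
\end{equation}
\end{lemma}

\pf
On vectors with at most $d$ quanta, $\cC'+\cA'$ is a bounded antisymmetric map $H\to H^*$. By (\ref{basic}) with $\om_1=1$ and $\om_2=d^{-1}+q^2$, the norm of $\cA'$ there is $O(d^{3/4})$. Existence follows by truncating in $\cN$, applying Lions' theorem and taking a weak limit.

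Let $\psi$ be a weak solution and $\chi$ a smooth cutoff equal to $1$ near $0$. Then $\psi_d=\chi(\cN/d)\psi$ solves the equation with truncated data and the additional source $[\chi(\cN/d),\cA']\psi$. This source is $O(d^{-1/4})$ in $L^2([0,T];H^*)$. Since $\partial_t\psi_d\in L^2([0,T];H^*)$, the energy identity holds for $\psi_d$ and for $\psi_d-\psi_{d'}$. Letting $d,d'\to\infty$ gives continuity and (\ref{energy}), and hence uniqueness. \qed

\smallskip
We denote by $P_t$ and $P_t^0$ the contraction semigroups so obtained from $L$ and $L_0$.

\subsection{The stationary process and its height}

As in \cite{GP2}, a \emph{stationary solution} is a distribution valued process $u$ with three properties:
\begin{itemize}
\item each $u(t)$ has law $\mu$;
\item $\E|\int F(t,u(t))dt|^2\ls\int\|\cD^{-1/2}F(t)\|^2dt$;
\item $F(u(t))-\int_0^tLF(u(s))ds$ is a martingale for every cylinder polynomial $F$.
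\end{itemize}
The second property gives a meaning to the integral in the third. Such processes are obtained as limits of Galerkin approximations by the standard compactness argument; see \cite{GuJ} and \cite[Sections 4 and 5]{GP2}.

If $Y$ is bounded and measurable at time $t_0$, these properties say that $\E[Y|u(t)]$, $t\ge t_0$, is a weak solution for $L^*$. By Lemma \ref{wp}, $u$ is the stationary Markov process with semigroup $P_t$. In the same way, by (K1) of Appendix A, $P_t^0$ is the semigroup of $n$ independent Cole--Hopf solutions.

\begin{lemma}\label{curr}
For real $f\in C_c^\infty(\R)$ and $\bar t=\max(t,1)$,
\[
\E\big|u_i(t,f(\cdot-c_it))-u_i(0,f)\big|^2\ls \bar t^{\,2-1/\g}\|f'\|_2^2+\bar t\,\big\||\partial_x|^{\g/2}f\big\|_2^2 .
\]
\end{lemma}

\pf
Let $F_r=u_i(f(\cdot-c_i(t-r)))=e^{r\cC}F_0$ and $\psi(r)=P_rF_0-F_r$. Then $\partial_r\psi=L\psi+(\cA-\frac12\cD)F_r$. The left side equals
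\[
-2\la F_t,\psi(t)\ra=\int_0^t\big(\la(2\cA+\cD)F_r,\psi(r)\ra+\la F_r,\cD F_r\ra\big)dr .
\]
By (\ref{energy}) this is $\ls\int_0^t(\|(\bar t^{-1}+\cD)^{-1/2}\cA F_r\|^2+\la F_r,\cD F_r\ra)dr$. The vector $\cA F_r$ has two quanta, and the first term in the integrand is $\ls\|f'\|_2^2\int(\bar t^{-1}+|p|^\g)^{-1}dp$. \qed

\smallskip
Fix a smooth probability density $\rho$ with compact support. For $R\in2^{\mathbb N}$ put
\[
h_i^R(t,x)=\int \frac1R\,\rho\Big(\frac{y-c_it}R\Big)\Big(\int_y^xu_i(t,z)dz\Big)dy .
\]
This is the height relative to its average over a moving window, and it is a function of $u(t)$. The height in Theorem \ref{thmFP} is $h_i(t,x)=\lim_{R\to\infty}(h_i^R(t,x)-h_i^R(0,0))$, the usual centered integrated current. The limit exists because Lemma \ref{curr} applies to the difference between $R$ and $2R$. Summing these differences,
\begin{equation}\label{window}
\E\big|h_i(t,x)-h_i^R(t,x)+h_i^R(0,0)\big|^2\ls\bar t^{\,2-1/\g}R^{-1}+\bar t\,R^{1-\g}.
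\end{equation}
For the decoupled system the same definition gives the centered Cole--Hopf solution. By (K2), the right side of (\ref{window}) can then be replaced by $\bar t^{\,4/3}R^{-1}$.

\section{Smoothing estimate for the KPZ equation}

This section concerns only $P_t^0$. A component with parameters $(g,c)$ has the form $g^{-1}h(g^4t,g^2(x-ct))$, where $h$ has parameters $(1,0)$. This affects only constants, so the proofs are written for $g=1$, $c=0$. The adjoint $P_t^{0*}$ has parameters $(-g_i,-c_i)$. All results therefore hold for it with $h$ replaced by $-h$.

\subsection{Polymer representation of the gradient}

Let $Z_t(x,y)$ be the fundamental solution of the stochastic heat equation from $(0,x)$ to $(t,y)$. For the initial profile $h$,
\[
\pi_t(x,y):=\frac{\delta h(t,y)}{\delta h(x)}=\frac{e^{h(x)}Z_t(x,y)}{\int e^{h(z)}Z_t(z,y)dz},\qquad\int\pi_t(x,y)dx=1 .
\]
We write $\pi^i_t$ for the kernel of the $i$th component. Call a function $p(x,h_i)\ge0$ \emph{peaked} if it is a nonincreasing function of the path $h_i(\cdot)-h_i(x)$, and changes by at most a factor $e^{g_i\,{\rm osc}f}$ when a bounded $f$ is added to $h_i$. The kernel $\pi_t^i(x,y)$ is peaked, and so are its averages over $y$ and over the noise. Put
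\[
m^i_t(x,h_i)=\E\Big[\int\pi_t^i(x,y)dy\,\Big|\,h\Big],\qquad \bar m_t^i=\frac1t\int_t^{2t}m_s^i\,ds .
\]

\begin{lemma}\label{mass}
(i) If $\psi\in{\rm Dom}\,\cK$, then for almost every $t$,
\[
\sum_i\E\int|\nabla_{i,x}P_t^0\psi|^2\,m_t^i(x)^{-1}dx\le\|\nabla\psi\|^2 .
\]
(ii) $\bar m_t^i(0)\to0$ in $\mu$-probability as $t\to\infty$.
\end{lemma}

\pf
(i) For a bounded smooth cylinder function,
\[
\nabla_{i,x}P_t^0\psi=\E\Big[\int\pi^i_t(x,y)\nabla_{i,y}\psi(h(t))dy\,\Big|\,h\Big].
\]
Use the Cauchy--Schwarz inequality, $\int\pi^i_tdx=1$, and stationarity. The general case follows by approximation and Fatou's lemma, since by (\ref{energy}) the gradients $\nabla P_t^0\psi$ converge in $L^2(dt)$.

(ii) Let $U_J$ be the event that $h(4^j)-h(0)>2^j$ for at least $0.12J$ of the indices $1\le j\le J$. A standard normal variable exceeds $1$ with probability above $0.15$. Hence $\mu(U_J)\to1$ by the ergodic theorem. By Markov's inequality it suffices to show that $\lim_J\limsup_t\E[m_t(0)\one_{U_J}]=0$.

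By translation invariance this expectation is the probability that $h(X+\cdot)\in U_J$, where $X$ has density proportional to $e^{h+h'}$ and $h'=\log Z_t(\cdot,0)$. Let $I=[-\Lambda t^{2/3},\Lambda t^{2/3}]$. By (K2), $X\in\frac12I$ with probability close to one when $\Lambda$ is large. Normalizing the density on $I$ instead of $\R$ only increases it on $I$. By (K5) we may then assume that $h'$ is a Brownian motion independent of $h$.

Now $S=h+h'$ and $D=h-h'$ are independent, and $X$ is sampled from $e^S$. Thus $D(X+\cdot)-D(X)$ is a Brownian motion of variance $2$. For large $t$,
\[
\P\big(X\in\tfrac12I,\ S(X+4^j)-S(X)>a\big)\le e^{-a}.
\]
So the expected number of $j\le J$ for which the increment of $S$ exceeds $0.1\cdot2^j$ is bounded. For any other $j$, the increment of $h=(S+D)/2$ can exceed $2^j$ only if that of $D$ exceeds $1.9\cdot2^j$. This has asymptotic frequency below $0.1$. \qed

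\subsection{Two lemmas}

\begin{lemma}\label{hyper}
Let $\zeta=\one(\cK\le2\k)\zeta\in\cF$. Let $Y\ge0$ be a function of $u_i$ restricted to an interval $I$, which is unchanged when a constant is added to $u_i$. Then
\[
\E[|\zeta|^2Y]\le e^{8\k^2|I|^2}\,\|Y\|_{L^2}\,\|\zeta\|^2 .
\]
\end{lemma}

\pf
Let $Q$ be the projection onto mean zero functions supported in $I$, in the $i$th component. By Poincar\'e's inequality, $Q\le|I|^2k^2$. Apply the Cauchy--Schwarz inequality and Nelson's $L^2\to L^4$ inequality in the Gaussian variables belonging to $Q$, with the other variables fixed. This gives the bound $\|Y\|_{L^2}\la\zeta,3^{\dG(Q)}\zeta\ra$. Finally,
\[
3^{\dG(Q)}=\Gamma(1+2Q)\le\Gamma(1+2|I|^2k^2)\le e^{2|I|^2\cE}.\eqno\qed
\]

\begin{lemma}\label{shield}
For $\Lambda\ge1$ there is $c_\Lambda>0$ with the following property. Let $\ell\ge1$, and let $r/\ell$ and $W/r$ be large enough. Then there is an event of probability at least $c_\Lambda$, determined by the noise in $[0,r^{3/2}]\times[-W,W]$, on which
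\begin{equation}\label{shieldeq}
\int_{-\ell}^\ell Z_t(x,y)dx\le e^{-3\Lambda\sqrt r}\int_{r\le|x|\le2r}Z_t(x,y)dx\qquad\text{for all }t>r^{3/2},\ y\in\R .
\end{equation}
\end{lemma}

\pf
Let $\tau=r^{3/2}$. Let $Z^\circ(x)$ be the part of $Z_\tau(x,0)$ which comes from paths staying in $(-W,W)$. The event is
\[
\int_{-\ell}^\ell Z^\circ\le e^{-3\Lambda\sqrt r}\min\Big(\int_r^{2r}Z^\circ,\ \int_{-2r}^{-r}Z^\circ\Big).
\]
By (K4), with probability bounded below,
\[
\sup_{|x|\le\ell}\log Z_\tau(x,0)+4\Lambda\sqrt r\le\inf_{r\le|x|\le2r}\log Z_\tau(x,0).
\]
Indeed, the limiting parabolic Airy$_2$ process has a valley of any prescribed depth at $0$ with positive probability, by its Brownian Gibbs property. By (K6) and shear invariance, $Z^\circ(x)/Z_\tau(x,0)\to1$ in probability as $W/r\to\infty$, uniformly in $|x|\le2r$. So with probability close to one this ratio exceeds $\frac12$ on half of each side interval. This proves the bound on the probability.

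Call a path from $(0,x)$ to $(\tau,y)$ \emph{right} if it first leaves $(-W,W)$ at $W$, or if it never leaves and $y\ge0$. Let $x\in[-\ell,\ell]$ and $x'\in[r,2r]$. Before leaving the strip, a right path from $x$ meets any path counted in $Z^\circ(x')$. Exchanging the two paths after their first meeting gives
\[
Z^{\rm right}_\tau(x,y)\,Z^\circ(x')\le Z^\circ(x)\,Z_\tau(x',y).
\]
For mollified noise this is the strong Markov property, and it passes to the limit by (K1). Integrate over $x$ and $x'$, and add the mirror inequality. This proves (\ref{shieldeq}) at time $\tau$ for almost every $y$. The Chapman--Kolmogorov equation extends it to later times. \qed

\subsection{The estimate}

\begin{proposition}\label{static}
Fix a small $\delta>0$. Let $\k$ be small enough and $\k^{-3/2}\le t\le2\k^{-3/2}$. If $\psi$ and $P_t^0\psi$ belong to ${\rm Dom}\,\cK$, then
\[
\|\Pi_\k P^0_t\psi\|^2\ls\k^{-12\delta}\big(\|\psi\|^2-\|P_t^0\psi\|^2\big)+\|\nabla\psi\|^2+\|\nabla P_t^0\psi\|^2 .
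\]
\end{proposition}

\pf
Let $\phi=\Pi_\k\phi$ be a unit vector. Then $\phi=\sum_i\nabla_i^*\nabla_i\cE^{-1}\phi$. We fix $i$, drop it from the notation, and bound $\la\nabla^*\zeta,P_t^0\psi\ra$ for $\zeta=\nabla_i\cE^{-1}\phi$. We have
\[
\|\zeta\|\le\k^{-1},\qquad\|\partial_x\zeta\|+\|\nabla\zeta\|\ls1,
\]
and Lemma \ref{hyper} applies to $\zeta(x)$ and to $\partial_x\zeta(x)$.

\smallskip\noindent\emph{(i) Blocks.}
Put $\ell=\k^{-1+4\delta}$, $W=\k^{-1+\delta}$, $x_j=j\ell$ and $B_j=[x_j-\ell,x_j+\ell]$. With a smooth partition of unity on scale $\ell$, write $\zeta=\sum_j\zeta_j$, where $\zeta_j$ is supported in $B_j$. The standard bound $\|\nabla^*\zeta_j\|^2\le\|\partial_x\zeta_j\|^2+\|\nabla\zeta_j\|^2$ for the Gaussian divergence gives
\begin{equation}\label{div}
\sum_j\|\nabla^*\zeta_j\|^2\ls\k^{-8\delta}.
\end{equation}
Let $v_j=(h(x_j+W)-h(x_j-W))/2W$ be the local slope, and put
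\[
\tilde h_j(y)=h(x_j+y)-h(x_j+\ell)-v_j(y-\ell).
\]
A \emph{trial scale} is a power of $4$ in $[\ell\k^{-\delta},\ell\k^{-2\delta}]$. There are $J\asymp\delta\log\k^{-1}$ of them. Call $j$ \emph{good} if
\begin{itemize}
\item[(a)] $\sup_{r\le|y|\le2r}|\tilde h_j(y)|\le\Lambda\sqrt r$ for some trial scale $r$, and
\item[(b)] $|v_j-v_l|\le\frac12W^{-3/2}|x_j-x_l|$ whenever $|x_j-x_l|\ge\k^{-1}$.
\end{itemize}
These conditions are unchanged when a linear function, or a function supported in $B_j$, is added to $h$.

The sum over trial scales of $r^{-1/2}\sup_{r\le|y|\le2r}|\tilde h_j|$ has mean $O(J)$. Its Lipschitz constant in $u\in L^2(\R)$ is $O(\sqrt J)$. By Gaussian concentration we can fix $\Lambda=\Lambda(\delta)$ so that (a) fails with probability at most $\k^4$. The inequality in (b) at distance $d$ fails with probability at most $2e^{-cd^2/W^2}$, and it involves an interval of length at most $2d$. Since $\k W=\k^\delta$, Lemma \ref{hyper} gives
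\[
\Big\|\sum_j\one(j\text{ not good})\,\zeta_j\Big\|^2\ls\k^2\|\zeta\|^2\le1 .
\]
So the blocks which are not good contribute $\ls\|\nabla P_t^0\psi\|$.

\smallskip\noindent\emph{(ii) Conditioning on shields.}
For good $j$ let $r$ be the smallest scale in (a). Take the event of Lemma \ref{shield} for the noise seen from the point which starts at $x_j$ and moves with velocity $-v_j$. Given $h$, this sheared noise is again white. Let $\om_j$ be the indicator of the event divided by its conditional probability. Then $\E[\om_j|h]=1$ and $\om_j\le c_\Lambda^{-1}$. The good blocks contribute
\begin{equation}\label{split}
\E\Big[\psi(h(t))\sum_{j\text{ good}}(1-\om_j)\overline{\nabla^*\zeta_j}\Big]
+\E\Big[\psi(h(t))\sum_{j\text{ good}}\om_j\overline{\nabla^*\zeta_j}\Big].
\end{equation}
By (b), the space-time boxes of good blocks at distance at least $\k^{-1}$ are disjoint. The corresponding $\om_j$ are then independent given $h$. Hence the first sum has conditional mean zero, and by (\ref{div}) its second moment is $\ls(\k\ell)^{-1}\k^{-8\delta}=\k^{-12\delta}$. Moreover
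\[
\E|\psi(h(t))-P_t^0\psi(h)|^2=\|\psi\|^2-\|P_t^0\psi\|^2 .
\]
This gives the first term of the proposition.

\smallskip\noindent\emph{(iii) The shielded term.}
It remains to bound the second term of (\ref{split}) by a multiple of $\|\nabla\psi\|$. By density we may take $\psi$ to be a bounded smooth cylinder function. Neither $\om_j$ nor the goodness of $j$ depends on $h$ inside $B_j$. So we can integrate by parts in $h$ with the noise fixed, and obtain
\[
\E\iint\sum_{j\text{ good}}\om_j\overline{\zeta_j(x)}\,\pi_t(x,y)\,\nabla_y\psi(h(t))\,dx\,dy .
\]
Let $\pi^W_t\ge\pi_t$ be the kernel whose denominator is restricted to $|z-x_j|\le W$. Define
\[
Y_j=\one(\text{(a) holds})\ \E\Big[\om_j\int dy\int_{B_j}\pi_t^W(x,y)dx\,\Big|\,h\Big].
\]
By the Cauchy--Schwarz inequality and $\int\pi_tdx=1$, the square of our term is
\[
\ls\|\nabla\psi\|^2\sum_j\E\Big[Y_j\sup_{B_j}|\zeta|^2\Big]\ls\|\nabla\psi\|^2\sum_j\int_{B_j}\E\big[Y_j(|\zeta|^2+|\partial_x\zeta|^2)\big]dx .
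\]
The variable $Y_j$ depends only on $u$ in $[x_j-W,x_j+W]$. By shear invariance it is unchanged when a constant is added to $u$. By Lemma \ref{hyper} it therefore suffices to prove $\|Y_j\|_{L^2}\ls\k^2$.

We work in the sheared coordinates, where the profile is $\tilde h_j$ and the block is $B=[-\ell,\ell]$. On $\{\om_j>0\}$, (a) and (\ref{shieldeq}) give
\[
\int_B\pi_t^W(x,y)dx\le\min\big(1,\exp(\sup_B\tilde h_j-2\Lambda\sqrt r)\big).
\]
Since $r\ge\ell\k^{-\delta}$, the right side has $L^2$ norm smaller than any power of $\k$. This handles $|y|\le\k^{-10}$.

For $y>\k^{-10}$ keep only $z\in[2\ell,3\ell]$ in the denominator. Write $Z_t$ as the heat kernel times $\tilde Z_t$. By Jensen's inequality,
\[
\int_B\pi_t^W(x,y)dx\le\min\big(1,\,e^{X_y-\ell y/2t}\big),
\]
where
\[
X_y=\mathop{\rm osc}_{[-3\ell,3\ell]}\tilde h_j+\log\Big(\frac1\ell\int_B\tilde Z_t(x,y)dx\Big)-\frac1\ell\int_{2\ell}^{3\ell}\log\tilde Z_t(z,y)dz .
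\]
By (K3), $\|X_y^+\|_{L^4}\ls t$. So the $L^2$ norm of the last bound is $\ls t^4y^{-2}$, and its integral over $y>\k^{-10}$ is $\ls\k^4$. Negative $y$ are treated in the same way. \qed

\medskip
Fix $\g_0\in(\frac32,\g')$. Let $X$ be the space of functions $[0,T]\to\cF$ with the norm
\[
\|\psi\|_X^2=\int_0^T\la\psi,(T^{-1}+\cK^{\g_0}+\cK^2)\psi\ra\,d\tau,
\]
and let $X^*$ be its dual. Let $\cG f$ be the solution of $\partial_\tau\psi=L_0\psi+f$, $\psi(0)=0$.

\begin{theorem}\label{smooth}
Uniformly in $T\ge1$, the function $\psi=P^0_\cdot F+\cG f$ satisfies
\[
\sup_\tau\|\psi(\tau)\|+\|\psi\|_X\ls\|F\|+\|f\|_{X^*}.
\]
If $F=0$, then for every $t>0$,
\begin{equation}\label{old}
\int_0^Td\tau\int_0^{2t}\|\nabla P_s^0\psi(\tau)\|^2ds\ls t\,\|f\|_{X^*}^2 .
\end{equation}
\end{theorem}

\pf
Let $\Theta$ be the norm of $\cG:X^*\to X$. For each $T$ it is finite, by (\ref{energy}). Take $\|f\|_{X^*}=1$ and $\psi=\cG f$. Extend $f$ by zero to $\R$, so that $\psi$ is defined for all times. By (\ref{energy}),
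\begin{equation}\label{theta}
\sup\|\psi\|^2+\int\|\nabla\psi\|^2\ls\Theta .
\end{equation}
The function $e_\tau(s)=\psi(\tau+s)-P_s^0\psi(\tau)$, $0\le s\le 2t$, is the solution with source $f\one_{[\tau,\tau+2t]}$. Apply (\ref{theta}) to it and integrate over $\tau$:
\[
\int d\tau\Big(\sup_{s\le2t}\|e_\tau(s)\|^2+\int_0^{2t}\|\nabla e_\tau(s)\|^2ds\Big)\ls t\,\Theta .
\]
Together with (\ref{theta}) this gives (\ref{old}), with $\tau$ running over $\R$ and an extra factor $\Theta$.

Now take $t=\k^{-3/2}$ and apply Proposition \ref{static} to $\psi(\tau)$ at the times $s\in[t,2t]$. We have
\[
\|\psi(\tau)\|^2-\|P_s^0\psi(\tau)\|^2\le\int_0^{2t}\|\nabla P_{s'}^0\psi(\tau)\|^2ds' .
\]
Averaging over $s$ and integrating over $\tau$, we find
\[
\int\|\Pi_\k\psi\|^2d\tau\ls\k^{-3/2-12\delta}\,\Theta .
\]
Choose $12\delta<\g_0-\frac32$, multiply by $\k^{\g_0}$, and sum over small $\k$. The other $\k$ and the term $T^{-1}$ are covered by (\ref{theta}). The result is $\Theta^2\ls\Theta$, so $\Theta\ls1$. The bound on $P^0_\cdot F$ is dual to the bound on $\sup_\tau\|\cG f\|$ for the adjoint semigroup. \qed

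\section{Coupling of long waves}

\subsection{Weights}

\begin{lemma}\label{weights}
Let $\nu\ge0$ and $w=(1+\cB)^\nu$. Then
\[
\sup_t\|wP_tF\|^2+\int_0^\infty\|w\cD^{1/2}P_tF\|^2dt\ls\|wF\|^2 .
\]
The first bound of Theorem \ref{smooth} holds with $w\psi,wF,wf$ in place of $\psi,F,f$.
\end{lemma}

\pf
By monotone convergence it suffices to treat $w=\min(1+\cB,B)^\nu$, uniformly in $B$. Since $b$ is subadditive, $|b(p)+b(q)-b(k)|\le2b(p)$. Therefore
\[
|w(\cB+b(p)+b(q))-w(\cB+b(k))|\ls b(p)\,w(\cB)/(1+\cB).
\]
In $\la\phi,[w,\cA_+]\psi\ra$ this operator stands between $a_j(p)a_l(q)\phi$ and $a_i(k)\psi$. We argue as for (\ref{basic}), with $\om_1=b$ and $\om_2=|q|^\g$. By the choice of $\beta$,
\[
\om(k)\ls k^2\int_{|p|\le|q|}b(p)|q|^{-\g}dp\ls|k|^{3+\beta-\g}=|k|^\g .
\]
Hence, for $\cA$ and equally for $\cA^0$,
\begin{equation}\label{comm}
|\la\phi,[w,\cA]\psi\ra|\ls\|(1+\cB)^{-1/4}\cE_\g^{1/2}\phi\|\ \|(1+\cB)^{-1/4}\cE_\g^{1/2}w\psi\| .
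\end{equation}

For $\psi=P_tF$ apply (\ref{energy}) to $w\psi$, whose source is $[w,\cA]\psi$. Split (\ref{comm}) according to whether $\cB$ exceeds a large constant. The source term is then at most $\frac12\la w\psi,\cD w\psi\ra+C\la\psi,\cD\psi\ra$, which proves the first claim.

For the second claim, (\ref{comm}) and (\ref{holder}) give
\[
\|[w,\cA^0]\psi\|_{X^*}\ls\|(1+\cB)^{-1/8}w\psi\|_X\le\varepsilon\|w\psi\|_X+C_\varepsilon\|\psi\|_X .
\]
Apply Theorem \ref{smooth} to $w\psi$ and take $\varepsilon$ small. \qed

\smallskip
We say that an operator $Y$ between two spaces has \emph{tame norm} $\ls\varepsilon$ if
\[
\|(1+\cB)^\nu Y\psi\|\le C_\nu\,\varepsilon\,\|(1+\cB)^{\nu+2}\psi\|\qquad\text{for all }\nu\ge0,
\]
in the respective norms. All our norms are given by operators commuting with $\cB$, and $\cA_+[v]$ changes $\cB$ by at most $2$. So powers of $1+\cB$ can be moved from one side of (\ref{basic}) to the other.

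A \emph{local operator} is an operator $\chi(\cE)Y\chi(\cE)$, where $\chi\in C_c([0,\infty))$, $0\le\chi\le1$, and $Y$ is of one of two types:
\begin{itemize}
\item $Y=\cA[v]$, with $v$ smooth and compactly supported away from the lines $p=0$, $q=0$, $k=0$;
\item $Y=\sum_i\int{\rm i}\,\om_i(k)a_i^*(k)a_i(k)dk$, with real $\om_i\in C_c^\infty(\R\setminus\{0\})$.
\end{itemize}
A local operator is bounded and antisymmetric. It acts within a spectral subspace on which $\cK$ is bounded above and away from $0$.

\begin{lemma}\label{blocks}
(i) Let $|v|\ls1$. Then $\Pi_{\k'}\cA_+[v]\Pi_\k$ vanishes unless $\k'\ge\k/2$, and its tame norm on $\cF$ is
\[
\ls\k\,\k'^{1/2}\min(\k',1)^{-\beta}.
\]
The tame norm of $\cC\Pi_\k$ is $\ls\k+\k^{1-\beta}$.

(ii) Let $Y$ be $\cC$, or $\cA^0$, or the part of $\cV$ with $|q|>1/M$. There are local operators $Y_K$ which satisfy the bounds of (i) uniformly, and such that each block $\Pi_{\k'}(Y-Y_K)\Pi_\k$ tends to $0$ in tame norm as $K\to\infty$.
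\end{lemma}

\pf
(i) The support property follows from $p^2+q^2\ge k^2/2$. In the block we have $|q|\le2\k'$. Use (\ref{basic}) with $\om_1=\om_2=b$, for which $\om(k)\ls k^2\int_{|p|\le2\k'}b(p)^{-2}dp$. For $\cC$ use $|k|\ls(\k+\k^{1-\beta})b(k)$ when $|k|\le2\k$.

(ii) Cut the symbol off smoothly for $|q|>K$, and within distance $1/K$ of the three lines and of its discontinuities. Take $\chi=1$ on $[0,K]$. In a fixed block, the part of the error with $|k|\ls1/K$ has $\om(k)\ls K^{\beta-2}b(k)$. For any other $k$, the set of $p$ where the symbol was changed has measure $O(1/K)$. For $\cC$ only the part $|k|\ls1/K$ occurs. \qed

\subsection{Normal form}

For $M\ge1$ put
\[
\cS_M=\sigma\min\big(\cE_\g,\ M(\cK^{\g'}+\cK^\g)\big),\qquad\cD_M=\cE+\cS_M .
\]

\begin{proposition}\label{long}
There are local operators $\cV_M$ and numbers $\varepsilon_M\to0$ such that the semigroup $P_t^M$ of $L_M=L_0+\cV_M-\frac12\cS_M$ satisfies
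\[
\sup_{t\ge0}\|P_tF-P_t^MF\|\le\varepsilon_M\|(1+\cB)^5F\| .
\]
\end{proposition}

\pf
For $0<a<1$ let $H^a$ have the norm $\|(\cK^a+\cK)\psi\|$, and let $H^{-a}$ be its dual. By (\ref{holder}),
\[
\|\psi\|_{H^{\g/2}}\ls\|\cD^{1/2}\psi\|,\qquad \|\cD^{-1/2}f\|\ls\|f\|_{H^{-\g/2}} .
\]
Call a family of operators \emph{negligible} if its tame norm from $\|\cD^{1/2}\cdot\|$ to $\|\cD^{-1/2}\cdot\|$ tends to $0$ as $M\to\infty$. By (\ref{holder}), $\cD-\cD_M$ is supported on $\{1+\cB>M^4\}$, so it is negligible.

Let $\Omega=c_jp+c_lq-c_ik$. Then $[\cC,\cA[v]]=\cA[{\rm i}\Omega v]$. We divide the symbol of $\cV$ into three parts.

\smallskip\noindent\emph{(i) The part $|q|>1/M$.}
Only blocks with $\k'\ge1/2M$ occur. For fixed $M$, the bounds of Lemma \ref{blocks}(i) are summable over these blocks after division by $(\k^{\g/2}+\k)(\k'^{\g/2}+\k')$. By Lemma \ref{blocks}(ii) and dominated convergence, we can choose a local $\cV_M$ whose difference from this part is negligible.

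\smallskip\noindent\emph{(ii) The resonant part $|q|\le1/M$, $|\Omega|\le|q|^{5/4}$.}
Use (\ref{basic}) with $\om_1=b$ and $\om_2=|q|^\g$. We estimate the contribution to $|k|^{-\g}\om(k)$ of a dyadic shell $|q|\asymp\lambda$. In the shell $|k|\ls\lambda$.

If $j\ne l$, then for fixed $k$ the function $\Omega$ is affine in $p$, with slope $c_j-c_l\ne0$. So $p$ lies in an interval of length $O(\lambda^{5/4})$. The contribution is
\[
\ls\lambda^{2-\g}\,\lambda^{-\g}\,\lambda^{5(1-\beta)/4}=\lambda^{(1-9\beta)/4}.
\]
If $j=l\ne i$, then $\Omega=(c_j-c_i)k$, so $|k|\ls\lambda^{5/4}$. The contribution is
\[
\ls\lambda^{5(2-\g)/4}\,\lambda^{-\g}\,\lambda^{1-\beta}=\lambda^{(1-17\beta)/8}.
\]
Both exponents are positive. Summing over $\lambda\ls1/M$ shows that this part is negligible.

\smallskip\noindent\emph{(iii) The nonresonant part $|q|\le1/M$, $|\Omega|>|q|^{5/4}$.}
This part equals $[\cC,\cU]$, where $\cU=\cU_+-\cU_+^*$ has a symbol $\ls|q|^{-5/4}\one(|q|\le1/M)$. Put $\alpha=\frac14-\frac32\beta$. We claim that $\cU$ has tame norm $\ls M^{-\alpha}$ on $\cF$, and that $\Pi_{\k'}\cU_+\Pi_\k$ has tame norm
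\begin{equation}\label{Ublock}
\ls(\k/\k')\min(\k',M^{-1})^\alpha .
\end{equation}
To see this, restrict the symbol to $|q|\le\lambda$ and use (\ref{basic}) with $\om_1=\om_2=b$. Since $k^2/q^2\ls b(k)/b(q)$,
\[
\om(k)\ls b(k)\int_{|p|\le\lambda}|p|^{-1/2-3\beta}dp\ls b(k)\lambda^{2\alpha}.
\]
This proves the first claim, and also (\ref{Ublock}) for $\k'<8\k$. If $\k'\ge8\k$, then $|q|\asymp\k'$ in the block. The block then vanishes unless $\k'\ls1/M$, and (\ref{Ublock}) follows from Lemma \ref{blocks}(i).

Now $\alpha+\frac23-\frac\g2=\frac16-\frac74\beta>0$. Summing (\ref{Ublock}), we find that the tame norm of $\cU:H^{\g/2}\to H^{2/3}$ tends to $0$. (For $\k'\gtrsim1$ only comparable $\k$ occur, and one uses orthogonality instead of summing.) By duality the same holds for $\cU:H^{-2/3}\to H^{-\g/2}$.

Similarly $\frac32-\beta-\frac23-\frac\g2=\frac1{12}-\frac54\beta>0$. By Lemma \ref{blocks}(i) and (\ref{holder}), $L-\cC$ and $L_M-\cC$ therefore have tame norm $\ls1$, uniformly in $M$, as maps $H^{\g/2}\to H^{-2/3}$ and $H^{2/3}\to H^{-\g/2}$.

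\smallskip\noindent\emph{(iv) Conclusion.}
Let $\psi=P_tF$ and $\tilde\psi=\psi+\cU\psi$. In the weak sense,
\[
(\partial_t-L_M)\tilde\psi=f:=\big(L-L_M-[\cC,\cU]\big)\psi+\cU(L-\cC)\psi-(L_M-\cC)\,\cU\psi .
\]
The first bracket is negligible by (i) and (ii), and the other two terms are controlled by (iii). By (\ref{holder}), $\cD\le(1+\cB)\cD_M$. Hence
\[
\|\cD_M^{-1/2}f\|\le o(1)\,\|(1+\cB)^5\cD^{1/2}\psi\|\qquad(M\to\infty).
\]
By (\ref{energy}) and Lemma \ref{weights}, $\sup_t\|\tilde\psi(t)-P_t^M\tilde\psi(0)\|\le o(1)\|(1+\cB)^5F\|$. The same bound holds for $\sup_t\|\cU\psi(t)\|$. \qed

\section{Coupling of short waves}

In this section $M$ is fixed, and $\cP=L_M-L_0=\cV_M-\frac12\cS_M$. The map $\cP:X\to X^*$ is bounded uniformly in $T$, but it is not small.

\subsection{Detecting valleys}

The weight in Lemma \ref{mass} for the adjoint semigroup is $m_t^i(x,-h_i)$. Let $\chi_0(y)=\min(1,(y+2)^+)$. For $A\ge1$ and a time $t=t(A)$ to be chosen, put
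\begin{align*}
\theta_A^0(x,h)&=\max_i\chi_0\big(A^{-2}\log\bar m^i_t(x,-h_i)\big),\\
\theta_A(x,h)&=\min\Big(1,\int e^{-|z|/A}\,\theta_A^0(x+z,h)dz\Big).
\end{align*}
These functions act on gradients by multiplication. Where $\theta_A^0<1$ we have $\bar m_t^i(x,-h_i)\le e^{-A^2}$ for every $i$. The function $\theta_A$ is Lipschitz with constant $O(1/A)$, both in $x$ and in $h$ for the supremum norm. From $|\zeta(x)|^2\le\int_{x-1}^{x+1}(|\zeta|^2+2|\zeta||\partial_x\zeta|)$ we also get
\begin{equation}\label{sob}
\|\theta_A^0\zeta\|^2\ls\|\theta_A\zeta\|\,(\|\zeta\|+\|\partial_x\zeta\|).
\end{equation}

\begin{lemma}\label{fkg}
One can choose $t(A)\ge1$ so that $\E[p(x,h_i)^2\theta_A(x)]\le A^{-1}\E[p(x,h_i)^2]$ for every $i$, every $x$ and every peaked $p$.
\end{lemma}

\pf
Fix $A$, $z$ and $j$, and write $\bar m(h)=\bar m_t^j(x+z,-h_j)$. By dominated convergence in $z$ it suffices to show that
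\[
\E\big[p^2\,\one(\bar m>e^{-2A^2})\big]\le o(1)\,\E[p^2]\qquad(t\to\infty),
\]
uniformly in $p$. For $j\ne i$ this follows from independence and Lemma \ref{mass}(ii).

Let $j=i$. Let $h^\circ$ be $h_i$ with its increments between $x$ and $x+z$ set to zero. Let $O$ be $g_i$ times the oscillation of $h_i$ on that interval; it is independent of $h^\circ$. Replacing $h_i$ by $h^\circ$ changes $p$ and $\bar m$ by at most a factor $e^O$. As functions of $h^\circ(\cdot)-h^\circ(x)$, $p(h^\circ)$ is nonincreasing and $\bar m(h^\circ)$ is nondecreasing. This Gaussian process has nonnegative covariances, so it is positively associated \cite{Pi}. Conditioning on $O$, we bound the left side by
\[
\E[p(h^\circ)^2]\ \E\big[e^{2O}\,\one(\bar m(h^\circ)>e^{-2A^2-O})\big].
\]
The first factor is at most $\E[p^2]/\E[e^{-2O}]$. The second tends to $0$ by Lemma \ref{mass}(ii). \qed

\subsection{Outgoing sequences}

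Let $T\to\infty$ along a sequence. We write $\|\cdot\|_T$ for norms integrated in $L^2([0,T])$.

\begin{definition}
A sequence $\psi=(\psi_T)$, bounded in $X$, is \emph{outgoing} if
\begin{itemize}
\item[\rm(O1)] $\lim_{A\to\infty}\limsup_T\|\theta_A\nabla\psi\|_T=0$,
\item[\rm(O2)] $\lim_{B\to\infty}\limsup_T\|\one(\cB>B)\psi\|_X=0$,
\item[\rm(O3)] $\lim_T\int_{T-t}^T\|\nabla\psi\|^2d\tau=0$ for every $t>0$.
\end{itemize}
It is \emph{regular} if it takes values in the spectral subspace of $\cK$ for a fixed compact subset of $(0,\infty)$.
\end{definition}

The outgoing sequences form a linear space, closed for the seminorm $\limsup_T\|\cdot\|_X$. On regular sequences the norms $\|\cdot\|_X$, $\|\cdot\|_{X^*}$ and $\|\cdot\|_T$ are equivalent.

\begin{lemma}\label{local}
Let $Y$ be a local operator, or let $Y=\varphi(\cE,\cE_\g)$ with $\varphi\in C_c((0,\infty)\times[0,\infty])$. Then $Y$ maps outgoing sequences to regular outgoing sequences.
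\end{lemma}

\pf
Only (O1) needs proof. Choose $K\ge1$ so that all momenta in the symbol of $Y$, if it has one, exceed $1/K$ in absolute value. Let $\bar\theta_A$ be the conditional expectation of $\theta_A$ given the Fourier modes $|k|\le1/K$. It has the same Lipschitz bounds as $\theta_A$.

The remaining modes of $h$ form a stationary Gaussian field of variance $O(K)$. So $\theta_A$ is $O(\sqrt K/A)$-Lipschitz along their Cameron--Martin space, and its conditional variance is $O(K/A^2)$. Where $\cK$ is bounded, the number of quanta with $|k|>1/K$ is bounded. Hypercontractivity in these modes therefore gives, for every $C$,
\begin{equation}\label{bar}
\|(\theta_A-\bar\theta_A)\one(\cK\le C)\|_{\rm op}\to0\qquad(A\to\infty).
\end{equation}

Let $Y=\varphi(\cE,\cE_\g)$. Then $\nabla Y=\tilde Y\nabla$, where $\tilde Y=\varphi(\cE+k^2,\cE_\g+|k|^\g)$ and $k=-{\rm i}\partial_x$. A function $f$ with frequencies in $[-1,1]$ satisfies
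\[
\|f\|_\infty^2\ls\int|k|^{2-\g}|\hat f|^2dk\le\int|\hat f|^2dk,
\]
because $\g>1$. Hence the gradients of $\bar\theta_A$ for the Dirichlet forms of $\cE$ and $\cE_\g$ are $O(1/A)$, uniformly in $h$ and $x$. By the product rule, the commutators of $\bar\theta_A$ with $(1+\cE)^{-1}$, $(1+\cE_\g)^{-1}$ and $(1+k^2)^{-1}$ have norm $O(1/A)$. The Stone--Weierstrass theorem on $[0,\infty]^3$ gives $\|[\bar\theta_A,\tilde Y]\|_{\rm op}\to0$. By (\ref{bar}) and its adjoint, also $\|[\theta_A,\tilde Y]\|_{\rm op}\to0$. This proves (O1).

Now let $Y=\chi(\cE)Y'\chi(\cE)$ be local. By the previous case it suffices to treat $Y'\psi$ with $\psi$ regular and outgoing. Then $Y'\psi$ is regular, and by (\ref{bar}) we may use $\bar\theta_A$ in place of $\theta_A$. We have
\[
\nabla_yY'\psi=Y'\nabla_y\psi+\int Y_{y,x}\nabla_x\psi\,dx .
\]
Here $Y_{y,x}$ is a matrix whose entries are scalars, or creation and annihilation operators of modes $|k|>1/K$. The norms of the coefficients decay faster than any power of $|x-y|$, since the symbol is smooth and supported away from zero momenta.

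The operators $Y'$ and $Y_{y,x}$ commute with multiplication by $\bar\theta_A(y)$. They are bounded on vectors with a bounded number of quanta of momentum above $1/K$, and $\bar\theta_A$ does not change that number. Since $|\bar\theta_A(y)-\bar\theta_A(x)|\ls|x-y|/A$, we conclude that
\[
\|\bar\theta_A\nabla Y'\psi\|\ls\|\bar\theta_A\nabla\psi\|+A^{-1}\|\nabla\psi\| .\eqno\qed
\]

\begin{proposition}\label{out}
If $\psi$ is outgoing, then $\cG\cP\psi$ is outgoing and $\|(\cG\cP\psi)(T)\|\to0$.
\end{proposition}

\pf
The ratio $\cS_M/(\cK^{\g_0}+\cK^2)$ tends to $0$ as $\cK\to0$ and as $\cK\to\infty$. By Lemma \ref{local}, $\cP\psi$ is therefore a limit in $X^*$, uniformly in $T$, of regular outgoing sequences. By Theorem \ref{smooth} it suffices to prove both claims for $\cG f$, where $f$ is regular and outgoing. We extend $f$ by zero outside $[0,T]$. Property (O2) for $\cG f$ follows from Lemma \ref{weights}, applied to $\one(\cB\le B)f$.

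\smallskip\noindent\emph{(i) Long delays.}
Let $t=t(A)$ and $\zeta=\nabla\cE^{-1}f$, so that $f=\nabla^*\zeta$. By Lemma \ref{local} and (\ref{sob}), the quantity
\[
\varepsilon(A,T)=\|\theta_A^0\zeta\|_T+e^{-A^2/2}\|\zeta\|_T
\]
satisfies $\lim_A\limsup_T\varepsilon(A,T)=0$.

Let $\phi\in X$, extended by zero, and put $\phi_s(\tau)=P_s^{0*}\phi(\tau+s)$. Split $\zeta=\theta_A^0\zeta+(1-\theta_A^0)\zeta$. Apply Lemma \ref{mass}(i), for the adjoint, to the second part. We obtain
\begin{equation}\label{delay}
\frac1t\int_t^{2t}ds\int_0^T|\la\phi_s,f\ra|\,d\tau\le\varepsilon(A,T)\Big(\|\nabla\phi\|_T^2+\frac1t\int_t^{2t}\|\nabla\phi_s\|_T^2\,ds\Big)^{1/2}.
\end{equation}

Define $\cG_sf(\tau)=\int_0^sP_r^0f(\tau-r)dr$ and $\bar\cG_tf=t^{-1}\int_t^{2t}\cG_sf\,ds$. For $f'\in X^*$ let $\phi=\cG^*f'$ be the solution of the adjoint equation, run backward from time $T$. Then
\[
\int_0^T\la f',\cG f-\cG_sf\ra\,d\tau=\int_0^T\la\phi_s,f\ra\,d\tau .
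\]
By (\ref{delay}), and by Theorem \ref{smooth} and (\ref{old}) for the adjoint,
\begin{equation}\label{tail}
\|\cG f-\bar\cG_tf\|_X\ls\varepsilon(A,T).
\end{equation}

Next take $\phi(\tau)=P_{T-\tau}^{0*}\phi'$ with $\|\phi'\|=1$. Then $\phi_s=\phi\one(\tau\le T-s)$ and $\|\nabla\phi\|_T\le1$. Since $\la\phi',\cG f(T)\ra=\int_0^T\la\phi,f\ra d\tau$, (\ref{delay}) gives
\[
\|\cG f(T)\|\ls\varepsilon(A,T)+\int_{T-2t}^T\|f\|\,d\tau .
\]
Let $T\to\infty$, using (O3), and then $A\to\infty$. This proves the second claim.

\smallskip\noindent\emph{(ii) Short delays.}
By (\ref{tail}) it remains to verify (O1) and (O3) for $\bar\cG_tf$ with $t$ fixed. Let $L^{[K]}$ be $L_0$ with $\cC$ and $\cA^0$ replaced by the local operators of Lemma \ref{blocks}(ii). The block bounds of that lemma are summable after division by $(1+\k)(1+\k')$. So the tame norm of $(1+\cK)^{-1}(L_0-L^{[K]})(1+\cK)^{-1}$ tends to $0$. By (\ref{energy}) and Lemma \ref{weights},
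\[
\int_0^{2t}\|\nabla(P_r^0-e^{rL^{[K]}})F\|^2dr\le o(1)\,\|(1+\cB)^2F\|^2\qquad(K\to\infty).
\]
The left side is also at most $4\|F\|^2$. By (O2) for $f$, we may therefore replace $P_r^0$ by $e^{rL^{[K]}}$ in $\bar\cG_tf$. The error in $\limsup_T\|\nabla\cdot\|_T$ is arbitrarily small for large $K$.

The operator $L^{[K]}$ is bounded on an invariant spectral subspace of $\cK$ which contains the values of $f$. So the exponential series converges there in norm. Each of its terms is a power of $L^{[K]}$ applied to a convolution of $f$ in time with a bounded kernel supported in $[0,2t]$. Such a convolution is regular and outgoing, so each term is outgoing by Lemma \ref{local}. \qed

\begin{theorem}\label{compare}
Let $\|(1+\cB)^{1/2}F_T\|$ be bounded, and let $\psi^0(\tau)=P_\tau^0F_T$ satisfy {\rm(O1)} and {\rm(O3)}. Then
\[
\lim_{T\to\infty}\|P_TF_T-P_T^0F_T\|=0 .
\]
\end{theorem}

\pf
By Lemma \ref{weights}, $\psi^0$ is outgoing.

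We first show that $1-z\cG\cP$ has an inverse on $X$ which is bounded uniformly in $z\in[0,1]$ and $T$. The equation $(1-z\cG\cP)(\phi+e)=\phi$ means
\[
\partial_\tau e=(L_0+z\cP)e+z\cP\phi,\qquad e(0)=0 .
\]
It has a unique solution by Lemma \ref{wp}. We have
\[
|\la e,z\cP\phi\ra|\ls\la e,(\cE+z\cS_M)e\ra^{1/2}\,\la\phi,(\cK^{\g_0}+\cK^2)\phi\ra^{1/2},
\]
and the same bound holds for $|\la\phi,z\cP e\ra|$. The first bound and (\ref{energy}) give $\int\la e,(\cE+z\cS_M)e\ra\ls\|\phi\|_X^2$. The second then gives $\|z\cP e\|_{X^*}\ls\|\phi\|_X$. Since $e=z\cG\cP(\phi+e)$, Theorem \ref{smooth} yields $\|e\|_X\ls\|\phi\|_X$.

Write $I_z=(1-z\cG\cP)^{-1}$. If $|z'-z|$ is smaller than a constant independent of $z$ and $T$, the series
\[
I_{z'}=\sum_{d\ge0}\big((z'-z)I_z\cG\cP\big)^dI_z
\]
converges in norm, uniformly in $T$. By Proposition \ref{out}, if $I_z$ preserves outgoing sequences then so does $I_{z'}$. We reach $z=1$ from $z=0$ in finitely many steps. Hence $\psi^M=P_\cdot^MF_T=I_1\psi^0$ is outgoing. By Proposition \ref{out} again,
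\[
\|P_T^MF_T-P_T^0F_T\|=\|(\cG\cP\psi^M)(T)\|\to0 .
\]

Finally apply Proposition \ref{long} to $\one(\cB\le B)F_T$, and use contractivity for the rest of $F_T$. This gives
\[
\limsup_T\|P_TF_T-P_T^0F_T\|\ls\varepsilon_M(1+B)^5+B^{-1/2},
\]
with a constant independent of $M$ and $B$. Let $M\to\infty$ and then $B\to\infty$. \qed

\section{Long time limit}

We now prove Theorem \ref{thmFP}. Theorem \ref{thmBR} is its special case $(t,x)=(1,0)$, since $\mathfrak h(1,0)$ has the continuous law $F_0$. By (K4) the theorem holds for the decoupled system. So it suffices to show that the joint characteristic functions of the two systems differ by $o(1)$.

Put $N=T^{2/3}$ and choose a dyadic $R\asymp N^{1+\beta}$. For times $t\ls T$, the right side of (\ref{window}) is
\[
\ls N^{2+\beta/3}R^{-1}+N^{3/2}R^{1-\g}=o(N).
\]
For the decoupled system it is $\ls N^2/R=o(N)$. We may therefore replace $h_i(t,x)$ by $h_i^R(t,x)-h_i^R(0,0)$ in both systems.

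The characteristic function then takes the form $\E\prod_{j=0}^dF_j(u(Tt_j))$, with $0=t_0<\dots<t_d$ and $F_j=e^{{\rm i}u(f_j)}$. Here $u(f_j)$ is a fixed real linear combination of variables $N^{-1/2}h_i^R(Tt_j,x)$ with $|x-c_iTt_j|\ls N$. Define
\[
\Psi_d=F_d,\qquad\Psi_{j-1}=F_{j-1}\,P^0_{T(t_j-t_{j-1})}\Psi_j .
\]
We use the Markov property, $|F_j|=1$, and contractivity, and replace the semigroups one at a time. It is then enough to prove, for each $j\ge1$,
\[
\|(P_{T(t_j-t_{j-1})}-P^0_{T(t_j-t_{j-1})})\Psi_j\|\to0 .
\]
We check the three hypotheses of Theorem \ref{compare} for $\Psi_j$, with time horizon $T(t_j-t_{j-1})$.

\smallskip\noindent\emph{The weight.}
We have $|\hat f_j(k)|\ls N^{-1/2}\min(R,|k|^{-1})$. Hence $\int b|\hat f_j|^2\ls R^{1-\beta}/N\ls1$. By the product rule for the annihilation operators,
\[
\|\cB^{1/2}(F_j\psi)\|\le\|\cB^{1/2}\psi\|+C\|\psi\| .
\]
Together with Lemma \ref{weights}, this shows that $\|(1+\cB)^{1/2}\Psi_j\|$ is bounded.

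\smallskip\noindent\emph{Property (O1).}
$P_\tau^0\Psi_j$ is the conditional expectation, under the decoupled dynamics, of the exponential of ${\rm i}N^{-1/2}$ times a linear combination of heights and their averages. Therefore $|\nabla_{i,x}P_\tau^0\Psi_j|$ is at most $CN^{-1/2}$ times a sum of boundedly many functions
\[
p_{\tau+t'}(x,h_i)=\E\Big[\int\pi^i_{\tau+t'}(x,y)\,\lambda(dy)\,\Big|\,h\Big],
\]
where $\lambda$ is a probability measure and $0\le t'\ls T$. These functions are peaked. They are also the integrands in the Clark--Ocone formula for $\int h_i(t,y)\lambda(dy)$ given the initial profile. Hence, by (K2), for $t\ge1$,
\[
\int_0^t\E\int p_\tau(x)^2dx\,d\tau\le{\rm Var}\int\big(h_i(t,y)-h_i(0,y-c_it)\big)\lambda(dy)\ls t^{2/3}.
\]
By Lemma \ref{fkg}, the squared norm in (O1) is $\ls A^{-1}$.

\smallskip\noindent\emph{Property (O3).}
Call a uniformly bounded sequence of functions $F$ \emph{slow} if $\|P_t^0F-F\|\to0$ as $T\to\infty$, for each fixed $t$. This is equivalent to $\E|F(u(t))-F(u(0))|^2\to0$ under the decoupled dynamics. By the first form, slowness is preserved by the semigroup $P^0$. By the second, it is preserved by products. Each $F_j$ is slow, since heights change by $O(1)$ in $L^2$ in a fixed time. So $\Psi_j$ is slow. For any horizon $T'\ge t$,
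\[
\int_{T'-t}^{T'}\|\nabla P^0_\tau\Psi_j\|^2d\tau=\|P^0_{T'-t}\Psi_j\|^2-\|P^0_{T'}\Psi_j\|^2\le2\|P_t^0\Psi_j-\Psi_j\|\to0 .
\]
This completes the proof of Theorem \ref{thmFP}. \qed

\appendix
\section{Some known results on the KPZ equation}

These statements concern $\partial_th=\frac12\partial_x^2h+\frac12(\partial_xh)^2+\xi$, where $\xi$ is space-time white noise. The Cole--Hopf solution is $h(t,y)=\log\int e^{h(0,x)}Z_t(x,y)dx$. It is called stationary if $h(0,\cdot)$ is a standard two-sided Brownian motion.

\begin{itemize}
\item[(K1)] $Z_t(x,y)$ is continuous and positive, satisfies the Chapman--Kolmogorov equation, and is covariant under shears of the noise. It is the $L^2$ limit of Feynman--Kac integrals with mollified noise. The same holds with a restriction on the paths, and the ratio of the restricted to the full integral is the continuum polymer measure \cite{AKQ}. The derivative of the stationary Cole--Hopf solution is a stationary solution in the sense of section 2, with $\cD=\cE$ \cite{GJ1,GP1,GP2}.

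\item[(K2)] For the stationary solution and $t\ge1$, ${\rm Var}\,h(t,0)\ls t^{2/3}$. The two point function of $\partial_xh$ is a symmetric probability measure $S(t,dx)$ with $\int x^2S(t,dx)\ls t^{4/3}$ \cite{BQS}. Both quantities are bounded for $t\le1$. By Gaussian integration by parts, $S(t,dx)=\E\pi_t(x,0)\,dx$.

\item[(K3)] Let $\tilde Z_t(x,y)$ be $Z_t(x,y)$ divided by the heat kernel. Its law does not depend on $x,y$, and its mean is $1$. For $t\ge1$, $\E|\log\tilde Z_t|^4\ls t^4$. This is a weak consequence of the tail bounds in \cite{CG}.

\item[(K4)] Under the KPZ scaling, $\log Z_t(\cdot,0)+t/24$ converges in law, locally uniformly, to the parabolic Airy$_2$ process. The centered stationary solution converges to the stationary KPZ fixed point in finite dimensional distributions, with the scaling of Theorem \ref{thmFP} \cite{QS,Vi,Wu}. The law of the limit at $(1,0)$ is $F_0$ \cite{BCFV}. The parabolic Airy$_2$ process is the top line of an ensemble with the Brownian Gibbs property \cite{CH1}.

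\item[(K5)] For $\Lambda,\varepsilon>0$ there is $\varepsilon'>0$ such that the following holds for all $t\ge1$. If a set of paths on $[-\Lambda t^{2/3},\Lambda t^{2/3}]$ has Wiener measure at most $\varepsilon'$, then $\log Z_t(\cdot,0)-\log Z_t(0,0)$ belongs to it with probability at most $\varepsilon$. This follows from the Gibbs property of the KPZ line ensemble on an interval twice as long. The endpoint values and the inverse of the normalizing constant are tight in $t$ \cite{CH2}, and on the middle half of its interval a Brownian bridge has bounded density with respect to Brownian motion.

\item[(K6)] Let $X$ be the polymer path from $(0,0)$ to $(t,0)$ under the annealed law. The variables $t^{-2/3}\sup_{s\le t}|X(s)|$ are tight as $t\to\infty$ \cite{DZ}.
\end{itemize}

\begin{thebibliography}{99}\small
\bibitem{AKQ} T.~Alberts, K.~Khanin, and J.~Quastel, \emph{The continuum directed random polymer}, J. Stat. Phys. \textbf{154} (2014).
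\bibitem{BR} J.~Baik and E.~M. Rains, \emph{Limiting distributions for a polynuclear growth model with external sources}, J. Stat. Phys. \textbf{100} (2000).
\bibitem{BQS} M.~Bal\'azs, J.~Quastel, and T.~Sepp\"al\"ainen, \emph{Fluctuation exponent of the KPZ/stochastic Burgers equation}, J. Amer. Math. Soc. \textbf{24} (2011).
\bibitem{vB} H.~van Beijeren, \emph{Exact results for anomalous transport in one dimensional Hamiltonian systems}, Phys. Rev. Lett. \textbf{108} (2012).
\bibitem{BFS} C.~Bernardin, T.~Funaki, and S.~Sethuraman, \emph{Derivation of coupled KPZ-Burgers equation from multi-species zero-range processes}, Ann. Appl. Probab. \textbf{31} (2021).
\bibitem{BCFV} A.~Borodin, I.~Corwin, P.~L. Ferrari, and B.~Vet\H{o}, \emph{Height fluctuations for the stationary KPZ equation}, Math. Phys. Anal. Geom. \textbf{18} (2015).
\bibitem{CGMO} G.~Cannizzaro, P.~Gon\c{c}alves, R.~Misturini, and A.~Occelli, \emph{From ABC to KPZ}, Probab. Theory Relat. Fields \textbf{191} (2025).
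\bibitem{CGHSU} Z.~Chen, J.~de Gier, I.~Hiki, T.~Sasamoto, and M.~Usui, \emph{Limiting current distribution for a two species asymmetric exclusion process}, Comm. Math. Phys. \textbf{395} (2022).
\bibitem{CG} I.~Corwin and P.~Ghosal, \emph{KPZ equation tails for general initial data}, Electron. J. Probab. \textbf{25} (2020).
\bibitem{CH1} I.~Corwin and A.~Hammond, \emph{Brownian Gibbs property for Airy line ensembles}, Invent. Math. \textbf{195} (2014).
\bibitem{CH2} I.~Corwin and A.~Hammond, \emph{KPZ line ensemble}, Probab. Theory Relat. Fields \textbf{166} (2016).
\bibitem{DS} H.~Da Cunha and M.~Sasada, \emph{Stationary fluctuations for an exclusion process with mass and energy conservation}, arXiv:2606.01937.
\bibitem{DZloc} S.~Das and W.~Zhu, \emph{Localization of the continuum directed random polymer}, arXiv:2203.03607.
\bibitem{DZ} S.~Das and W.~Zhu, \emph{Short- and long-time path tightness of the continuum directed random polymer}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{60} (2024).
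\bibitem{DOV} D.~Dauvergne, J.~Ortmann, and B.~Vir\'ag, \emph{The directed landscape}, Acta Math. \textbf{229} (2022).
\bibitem{DaZh} D.~Dauvergne and L.~Zhang, \emph{Characterization of the directed landscape from the KPZ fixed point}, arXiv:2412.13032.
\bibitem{Do} B.~Doyon, \emph{Diffusion and superdiffusion from hydrodynamic projections}, J. Stat. Phys. \textbf{186} (2022).
\bibitem{FSS} P.~L. Ferrari, T.~Sasamoto, and H.~Spohn, \emph{Coupled Kardar-Parisi-Zhang equations in one dimension}, J. Stat. Phys. \textbf{153} (2013).
\bibitem{FS} P.~L. Ferrari and H.~Spohn, \emph{Scaling limit for the space-time covariance of the stationary totally asymmetric simple exclusion process}, Comm. Math. Phys. \textbf{265} (2006).
\bibitem{FH} T.~Funaki and M.~Hoshino, \emph{A coupled KPZ equation, its two types of approximations and existence of global solutions}, J. Funct. Anal. \textbf{273} (2017).
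\bibitem{GJ1} P.~Gon\c{c}alves and M.~Jara, \emph{Nonlinear fluctuations of weakly asymmetric interacting particle systems}, Arch. Ration. Mech. Anal. \textbf{212} (2014).
\bibitem{GJ2} P.~Gon\c{c}alves and M.~Jara, \emph{Density fluctuations for exclusion processes with long jumps}, Probab. Theory Relat. Fields \textbf{170} (2018).
\bibitem{GuJ} M.~Gubinelli and M.~Jara, \emph{Regularization by noise and stochastic Burgers equations}, Stoch. PDE: Anal. Comp. \textbf{1} (2013).
\bibitem{GP1} M.~Gubinelli and N.~Perkowski, \emph{Energy solutions of KPZ are unique}, J. Amer. Math. Soc. \textbf{31} (2018).
\bibitem{GP2} M.~Gubinelli and N.~Perkowski, \emph{The infinitesimal generator of the stochastic Burgers equation}, Probab. Theory Relat. Fields \textbf{178} (2020).
\bibitem{IS} T.~Imamura and T.~Sasamoto, \emph{Fluctuations for stationary $q$-TASEP}, arXiv:1701.05991.
\bibitem{Ka} T.~Kato, \emph{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. \textbf{162} (1966).
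\bibitem{MQR} K.~Matetski, J.~Quastel, and D.~Remenik, \emph{The KPZ fixed point}, Acta Math. \textbf{227} (2021).
\bibitem{MHKZ} E.~Medina, T.~Hwa, M.~Kardar, and Y.-C. Zhang, \emph{Burgers equation with correlated noise: Renormalization-group analysis and applications to directed polymers and interface growth}, Phys. Rev. A \textbf{39} (1989).
\bibitem{MS} C.~B. Mendl and H.~Spohn, \emph{Current fluctuations for anharmonic chains in thermal equilibrium}, J. Stat. Mech. (2015), P03007.
\bibitem{Pi} L.~D. Pitt, \emph{Positively correlated normal variables are associated}, Ann. Probab. \textbf{10} (1982).
\bibitem{PSSS} V.~Popkov, A.~Schadschneider, J.~Schmidt, and G.~M. Sch\"utz, \emph{Fibonacci family of dynamical universality classes}, Proc. Natl. Acad. Sci. USA \textbf{112} (2015).
\bibitem{QS} J.~Quastel and S.~Sarkar, \emph{Convergence of exclusion processes and the KPZ equation to the KPZ fixed point}, J. Amer. Math. Soc. \textbf{36} (2023).
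\bibitem{Sh} J.~Shatah, \emph{Normal forms and quadratic nonlinear Klein-Gordon equations}, Comm. Pure Appl. Math. \textbf{38} (1985).
\bibitem{Sp} H.~Spohn, \emph{Nonlinear fluctuating hydrodynamics for anharmonic chains}, J. Stat. Phys. \textbf{154} (2014).
\bibitem{Vi} B.~Vir\'ag, \emph{The heat and the landscape I}, arXiv:2008.07241.
\bibitem{Wu} X.~Wu, \emph{The KPZ equation and the directed landscape}, arXiv:2301.00547.
\end{thebibliography}
\end{document}
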